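\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definit}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label={\upshape(\roman*)}}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fq}{\mathbb F_{p^2}}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\bbra}[1]{\llbracket #1\rrbracket}
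\newcommand{\defeq}{\stackrel{\textrm{\tiny\upshape def}}{=}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}

\title{Finiteness properties of abelian-by-analytic pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime and $\Gamma$ a finitely generated pro-$p$ group with an abelian closed normal subgroup $A$ such that $Q=\Gamma/A$ is $p$-adic analytic. We attach to $A$ a set of characters of the Lie algebra of $Q$, and we prove that this set determines the integers $m$ for which $\Gamma$ is of type $\FP_m$. For abelian $Q$ this is a theorem of King and Kochloukova. We also show that the structure theory of finitely presented abelian-by-polycyclic groups has no pro-$p$ analogue. A finitely presented $\Gamma$ with $Q$ metacyclic need not be virtually nilpotent-by-nilpotent, and $Q$ can even have a simple Lie algebra while acting faithfully on an infinite $A$ of exponent $p$.
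\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Preamble}

In 1980, Bieri and Strebel characterized the finitely presented metabelian groups by means of a geometric invariant: a finitely generated metabelian group is finitely presented exactly when a certain subset of a sphere contains no pair of antipodal points (\cite{BS80}). Bieri and Groves then conjectured that the same subset governs the homological finiteness conditions $\FP_m$ (\cite{BG82}). Extensions of a non-abelian polycyclic group by an abelian group are much harder to analyse (see \cite{BrG95}). One of the main results about them is the theorem of Brookes, Roseblade and Wilson that such a group, if finitely presented, is virtually nilpotent-by-nilpotent (\cite{BRW97}).

A pro-$p$ group $\Gamma$ is of type $\FP_m$ if $H_i(\Gamma,\Fp)$ is finite for $i\leq m$, and type $\FP_2$ means finitely presented. Consider an extension of finitely generated pro-$p$ groups $\Gamma\to Q$ with abelian kernel,
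\begin{equation}\label{ext}
1\longrightarrow A\longrightarrow\Gamma\longrightarrow Q\longrightarrow 1,
\end{equation}
where $Q$ is $p$-adic analytic. Then $A$ is a finitely generated $\Zp\bbra Q$-module. King showed that $\Gamma$ is of type $\FP_m$ if and only if the $\Zp\bbra Q$-modules $H_i(A,\Zp)$, $i\leq m$, are finitely generated (\cite{Kin99a}). When $Q$ is {\it abelian}, he introduced the set of characters $Q\to\overline{\mathbb F}_p\bbra t^\times$ which kill the annihilator of $A$, and he proved that $\Gamma$ is finitely presented if and only if this set contains no nontrivial character together with its inverse (\cite{Kin99b}). He conjectured the corresponding criterion for $\FP_m$, which was proved by Kochloukova (\cite{Koc00}).

It is natural to ask for such an invariant, and such a criterion, for every analytic $Q$. One can also ask whether the theorem of \cite{BRW97} holds for pro-$p$ groups. The annihilator of $A$ is of little use when $Q$ is not abelian, since it can vanish for very small modules, and $Q$ may have no characters of infinite order. Wadsley proved an inequality of Bernstein type for Heisenberg groups (\cite{Wad07}), but to our knowledge both questions have remained open. We answer the first one positively and the second one negatively.

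\subsection{The invariant}

We use characters of the Lie algebra $\q$ of $Q$ in place of characters of $Q$. Let $K$ be a complete algebraically closed non-archimedean field of characteristic $p$. Its group of principal units $1+\m_K$ is a $\Qp$-vector space, and we call {\it character} a $\Qp$-linear map $\chi:\q\to1+\m_K$. Fix a small lattice $L\subset\q$. The map $\exp(X)\mapsto\chi(X)$ is not multiplicative, but on $Q_n\defeq\exp(p^nL)$ it is so up to an error which is far smaller than its distance to $1$.

\begin{definit}[Definition \ref{defdelta}]
Let $M$ be a finitely generated $\Fp\bbra Q$-module. Its {\it support} $\Delta_K(M)$ is the set of characters $\chi$ with the following property. For every $\eps\in(0,1)$ there are an integer $n$, a representation of $Q_n$ on a $K$-Banach space $V$ and a nonzero continuous $Q_n$-equivariant homomorphism $M\to V$ such that, in operator norm,
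\[\|\exp(X)-\chi(X)\|\leq\eps^{p^n}\quad\text{for all }X\in p^nL.\]
\end{definit}

The support does not depend on $L$. For $Q\cong\Zp^d$ it is the set of characters that kill the annihilator of $M$, as in King's definition (Lemma \ref{formal}).

\subsection{Results}

Our main theorem treats at once all closed subgroups of $\Gamma$ that contain $A$. It has no restriction on $p$, on $Q$ or on the extension.

\begin{thm}[Theorem \ref{main}]\label{I1}
Let $H$ be a closed subgroup of $Q$, with Lie algebra $\h$ and inverse image $\Gamma_H$ in $\Gamma$, and let $m\geq1$. The following are equivalent:
\begin{enumerate}
\item $\Gamma_H$ is of type $\FP_m$;
\item $A^{\hot m}$ is finitely generated over $\Zp\bbra H$ for the diagonal action;
\item for every $K$, if $\chi_1,\dots,\chi_m\in\Delta_K(A/pA)$ and $\chi_1\cdots\chi_m$ is trivial on $\h$, then every $\chi_i$ is trivial.
\end{enumerate}
\end{thm}

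In particular, $\Gamma$ is finitely presented if and only if no $\Delta_K(A/pA)$ contains a nontrivial character together with its inverse. The equivalence of (ii) and (iii) is a special case of the next result. Dually, this result says when an admissible smooth mod $p$ representation remains admissible on a closed subgroup.

\begin{thm}[Theorem \ref{restriction}]\label{I2}
A finitely generated $\Fp\bbra Q$-module $M$ is finitely generated over $\Fp\bbra H$ if and only if, for every $K$, no nontrivial element of $\Delta_K(M)$ is trivial on $\h$.
\end{thm}

Thus the support plays the role that Howe's wave front set (\cite{How81}) plays for real groups, and Theorem \ref{I2} is analogous to Kobayashi's criterion for admissible restriction (\cite{Kob98}). For ramified tori in forms of $\mathrm{GL}_2$, a sufficient condition for admissible restriction was recently given by Zhao (\cite{Zha26}).

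Here is an outline of the proofs. The first task is to produce points of the support when $M$ is not finitely generated over $\Fp\bbra H$. We complete $M$ for a weighted norm, as in \cite{ST03}, and view the result as the localization of $M$ to a polydisc in the space of characters. Its reduction is a finitely generated module over a commutative ring. This allows us to shrink the polydisc, one coordinate at a time, without killing the module (\S\ref{points}). The converse rests on an inequality of \L ojasiewicz type: finite generation over $\Fp\bbra H$ forces the filtrations of $M$ defined by $Q$ and by $H$ to be linearly equivalent (\S\ref{loja}). Both arguments exploit the smallness of commutators with high $p$-th powers, which is also the basis of \cite{AWZ08}. Finally, the homology of $A$ contains exterior powers rather than tensor powers. To pass from the former to the latter we show that a nontrivial point of the support occurs with infinite multiplicity (\S\ref{exterior}).

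When the action on $M$ extends to a noncompact group, the support is stable under that group. This gives the following application.

\begin{cor}[Corollary \ref{sln}]\label{I3}
The tensor product of two infinite-dimensional admissible smooth representations of $\SL_n(\Qp)$ over $\Fp$ is never admissible.
\end{cor}

In view of \cite{BRW97} and Corollary \ref{I3}, one might expect the conditions of Theorem \ref{I1} for $m=2$ to force $Q$ to act on $A/pA$ almost nilpotently. This is not so.

\begin{thm}[Theorems \ref{metacyclic} and \ref{quaternion}]\label{I4}\
\begin{enumerate}
\item For every $p$ there is a finitely presented pro-$p$ group $\Fp\bbra x\rtimes(\Zp\rtimes\Zp)$ in which no open subgroup is nilpotent-by-nilpotent.
\item Assume $p\equiv3\pmod4$ and $p\geq7$. Let $Q$ be the Sylow pro-$p$ subgroup of $\SL_1(D)$, where $D$ is the quaternion division algebra over $\Qp$. There is an infinite $\Fp\bbra Q$-module $A$, on which $Q$ acts faithfully, such that $A\rtimes Q$ is finitely presented.
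\end{enumerate}
\end{thm}

In (ii), the dual of $A$ is an infinite-dimensional admissible representation whose tensor square is admissible. To construct $A$ we start from a representation of $D^\times$ studied by Hu and Wang (\cite{HW24a}, \cite{HW24b}). We microlocalize its dual along one branch of its characteristic variety, following the construction of Breuil, Herzig, Hu, Morra and Schraen for $\mathrm{GL}_2$ (\cite[\S3.1]{BHH}). The result has dimension $2$ over a field $k(\!(y)\!)$. We prove that it is the sum of two lines stable under $Q$, on which a certain commutator acts, to first order, by $\pm cy^{(p+1)/2}$. The congruence on $p$ says that this exponent is even.

\subsection{Notation}\label{notation}

A {\it valued field} is an algebraically closed field of characteristic $p$, complete for a nontrivial non-archimedean absolute value. All seminorms are ultrametric. Modules over Iwasawa algebras are profinite, and $I(P)$ is the augmentation ideal of $\Fp\bbra P$. In a ring, $[a,b]\defeq ab-ba$.

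In \S\ref{support} and \S\ref{groups}, $Q$ is a compact $p$-adic analytic group of dimension $d$. We assume $d\geq1$, all statements being trivial for $d=0$. We fix a closed subgroup $H$ and a lattice $L\subset\q$ with $[L,L]\subset p^2L$. We take $L$ so small that $Q_n\defeq\exp(p^nL)$ and $H_n\defeq\exp(p^n(L\cap\h))$ are open uniform subgroups of $Q$ and $H$ for all $n\geq0$. We choose a basis $X_1,\dots,X_d$ of $L$ whose first $d'$ elements form a basis of $L\cap\h$, and we set
\[g_i\defeq\exp(X_i),\qquad\Lambda_n\defeq\Fp\bbra{Q_n},\qquad\m_n\defeq I(Q_n).\]

We use the following facts freely (see \cite{DDMS}). The elements of $Q_{n+j}$ are the $p^j$-th powers of those of $Q_n$, so $g-1\in\m_n^{p^j}$ for $g\in Q_{n+j}$. Commutators of elements of $Q_a$ and $Q_b$ lie in $Q_{a+b+1}$, and $\exp$ induces a group isomorphism $p^nL/p^{2n}L\cong Q_n/Q_{2n}$. The graded ring of $\Lambda_n$ for the $\m_n$-adic filtration is the polynomial ring on the symbols of the $g_i^{p^n}-1$. The Iwasawa algebras of $Q$ and $H$ over $\Fp$ and $\Zp$ are noetherian.

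\section{The support of an Iwasawa module}\label{support}

We define the support and prove Theorem \ref{I2}. In this section $M$ is a finitely generated $\Fp\bbra Q$-module.

\subsection{Definition and first properties}

We collect the formal properties of the support, and we show that the integer $n$ in its definition can be bounded in advance.

Let $K$ be a valued field. For a character $\chi:\q\to1+\m_K$ we put
\[|\chi|\defeq\max_{X\in L}|\chi(X)-1|=\max_i|\chi(X_i)-1|<1.\]

\begin{definit}\label{defdelta}
Let $0<\eps<1$. An {\it $\eps$-realization of $\chi$ of level $n$} consists of a representation of $Q_n$ by bounded operators on a $K$-Banach space $V$ and of a nonzero continuous $Q_n$-equivariant homomorphism $\iota:M\to V$, such that
\begin{equation}\label{real}
\|\exp(X)-\chi(X)\|\leq\eps^{p^n}\quad\text{for all }X\in p^nL.
\end{equation}
We let $\Delta_K(M)$ be the set of $\chi$ which have an $\eps$-realization for every $\eps$.
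\end{definit}

Put $\theta=\max(\eps,|\chi|)$. Then (\ref{real}) gives $\|g-1\|\leq\theta^{p^n}$ for $g\in Q_n$. So $\Lambda_n$ acts on $V$ by operators of norm at most $1$, and $\iota$ is $\Lambda_n$-linear. Since $(\exp(X)-\chi(X))^p=\exp(pX)-\chi(pX)$, an $\eps$-realization of level $n$ is also one of every higher level.

\begin{lem}\label{formal}\
\begin{enumerate}
\item The set $\Delta_K(M)$ does not depend on $L$, and it is closed under pointwise limits.
\item A continuous embedding of valued fields $K\to K'$ maps $\Delta_K(M)$ to $\Delta_{K'}(M)$. In particular $\Delta_K(M)$ is stable under $\chi\mapsto\chi^p$.
\item If $M'$ is a finitely generated module for a second group $Q'$, then $\Delta_K(M\hot M')=\Delta_K(M)\times\Delta_K(M')$ for the group $Q\times Q'$.
\item If $Q=Q_0$ is abelian, then $\chi\in\Delta_K(M)$ if and only if the homomorphism $\Lambda_0\to K$ defined by $\chi$ kills the annihilator of $M$.
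\end{enumerate}
\end{lem}
\begin{proof}
(i) If $p^aL'\subset L$, an $\eps$-realization of level $n$ for $L$ is an $\eps^{1/p^a}$-realization of level $n+a$ for $L'$. If $|\chi(X_i)-\chi'(X_i)|\leq\eps$ for all $i$, an $\eps$-realization of $\chi$ is also one of $\chi'$.

(ii) The embedding raises absolute values to a fixed positive power. Raise the norm of $V$ to the same power and extend scalars.

(iii) The completed tensor product of two $\eps$-realizations of the same level is an $\eps$-realization. Conversely, if $\iota$ is nonzero on $M\hot M'$, then $\iota(v\otimes v')\neq0$ for some $v,v'$, and we use the maps $\iota(-\otimes v')$ and $\iota(v\otimes-)$.

(iv) Let $f$ annihilate $M$. In an $\eps$-realization of level $n$, the element $f^{p^n}\in\Lambda_n$ kills a nonzero vector and is within $\eps^{p^n}$ of the scalar $\chi(f)^{p^n}$. Hence $|\chi(f)|\leq\eps$. Conversely, if $\chi$ kills the annihilator, then $M\otimes_{\Lambda_0,\chi}K\neq0$ by Nakayama's lemma, and we take this space for $V$.
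\end{proof}

\begin{lem}\label{level}
Let $0<\eps\leq\theta<1$, and let $n_0$ satisfy $\theta^{p^{n_0}}\leq\eps^{dp}$. Let $|\chi|\leq\theta$. Assume that for some $n$ there are a representation of $Q_n$ on a Banach space $V$, continuous for the operator norm, and a nonzero continuous equivariant homomorphism $\iota:M\to V$ such that
\begin{equation}\label{basis}
\|g_i^{p^n}-\chi(X_i)^{p^n}\|\leq\eps^{p^n}\quad(1\leq i\leq d).
\end{equation}
Then $\chi$ has an $\eps$-realization of level $n_0$.
\end{lem}
\begin{proof}
Note that (\ref{basis}) implies $\|g-1\|\leq\theta^{p^j}$ for $g\in Q_j$, $j\geq n$. The hypothesis passes from $n$ to $n+1$ by taking $p$-th powers. We show that it passes from $n+1$ to $n$ when $n\geq n_0$.

Let $V'$ be the representation of $Q_n$ induced from the representation $V$ of $Q_{n+1}$, with its supremum norm $\|\ \|_0$. By Frobenius reciprocity it receives a nonzero equivariant map from $M$. Put $r=\eps^{p^n}$ and $y_i=g_i^{p^n}-\chi(X_i)^{p^n}$. Every element of $V'$ is uniquely a sum $\sum y^\alpha v_\alpha$, where $y^\alpha=y_1^{\alpha_1}\cdots y_d^{\alpha_d}$, $0\leq\alpha_i<p$ and $v_\alpha\in V$. Its norm is $\max\|v_\alpha\|$. Define an equivalent norm by
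\[\Big\|\sum y^\alpha v_\alpha\Big\|\defeq\max r^{|\alpha|}\|v_\alpha\|.\]
Commutators in $Q_n$ lie in the normal subgroup $Q_{2n+1}$, so $\|[y_i,y_j]\|_0\leq\theta^{p^{2n}}\leq r^{dp}$. Hence, up to an error of norm at most $r^{dp}\|v\|\leq r^{|\alpha|+1}\|v\|$, the vector $y_iy^\alpha v$ can be computed as if the $y_j$ commuted. Since $\|y_i^pv\|\leq r^p\|v\|$ for $v\in V$, we get $\|y_i\|\leq r$ for the new norm, which is (\ref{basis}).

We may therefore assume $n=n_0$. For $X=p^n\sum a_iX_i$ we have $\exp(X)=g'\prod_i g_i^{p^na_i}$ with $g'\in Q_{2n}$. As $\|g'-1\|\leq\theta^{p^{2n}}\leq\eps^{p^n}$, (\ref{basis}) implies (\ref{real}).
\end{proof}

\subsection{Construction of points of the support}\label{points}

We prove the following half of Theorem \ref{I2}.

\begin{prop}\label{existence}
If $M$ is not finitely generated over $\Fp\bbra H$, then for some valued field $K$ the set $\Delta_K(M)$ contains a nontrivial character which is trivial on $\h$.
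\end{prop}

Let $C$ be a spherically complete valued field with $|C^\times|=\mathbb R_{>0}$, for instance the field of Hahn series over $\overline{\mathbb F}_p$ with real exponents. Let $\cO$ be its ring of integers and $\kappa$ its residue field. Fix integers $N\geq2$ and $n$ with $p^n>2N$, and set
\[\Lambda\defeq\Lambda_n,\qquad x_i\defeq g_i^{p^n}-1,\qquad\rho\defeq2^{-p^n}.\]
Give $x_i$ the weight $w_i=N$ if $i\leq d'$ and $w_i=1$ if $i>d'$. Let $F^j\Lambda$ be the closed span of the words in the $x_i$ of weight at least $j$. This is a multiplicative filtration by two-sided ideals which defines the topology of $\Lambda$. Put $|\lambda|\defeq\inf\{\rho^j:\lambda\in F^j\Lambda\}$. Since $[x_i,x_j]\in\m_n^{p^n}\subset F^{p^n}\Lambda$, the Leibniz rule gives
\begin{equation}\label{comm}
|[x_i,x_j]|\leq\rho^{2N+1},\qquad|[\lambda,x_j]|\leq\rho^N|\lambda|\quad(\lambda\in\Lambda).
\end{equation}

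In this subsection a {\it polydisc} is a product $D=\prod_iD(c_i,r_i)$ of closed discs in $C$ such that $D(c_i,r_i)\subset D(0,\rho^{w_i})$ and $r_i\geq\rho^N$. Fix finitely many generators $e_k$ of the $\Lambda$-module $M$. We let $\|\ \|_D$ be the largest seminorm on $M_C\defeq C\otimes_{\Fp}M$ such that
\begin{equation}\label{constraints}
\|e_k\|\leq1,\qquad\|\lambda v\|\leq|\lambda|\,\|v\|,\qquad\|(x_i-c_i)v\|\leq r_i\|v\|
\end{equation}
for all $k$, $\lambda$, $i$ and $v$. It can be described as follows. Write $v$ as a finite sum of terms $z\,a_1\cdots a_le_k$, where $z\in C$ and each $a_\nu$ is an element of $\Lambda$ or one of the $x_i-c_i$. Take the maximum of the bounds that (\ref{constraints}) gives for these terms. Then $\|v\|_D$ is the infimum of this maximum over all such expressions.

The seminorm does not depend on the centres $c_i$, and it decreases when $D$ shrinks. We say that $D$ {\it meets} $M$ if $\|\ \|_D\neq0$. By maximality, this holds if and only if $\max_k\|e_k\|_D=1$.

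Let $V_D$ be the separated completion of $M_C$, and let $\overline V_D$ be the quotient of its closed unit ball by its open unit ball. Choose $\tau_i\in C$ with $|\tau_i|=r_i$ and put $u_i\defeq(x_i-c_i)/\tau_i$. These operators have norm at most $1$, and $\|[u_i,u_j]\|\leq\rho$ by (\ref{comm}). So $\overline V_D$ is a module over the commutative ring $\kappa[u]=\kappa[u_1,\dots,u_d]$.

\begin{lem}\label{onb}
The space $V_D$ has an orthonormal basis consisting of ordered monomials $u^\alpha e_k$. In particular the $e_k$ generate $\overline V_D$ over $\kappa[u]$.
\end{lem}
\begin{proof}
Let $|\tau|=\rho$ and $\lambda\in F^j\Lambda$. Up to an operator of norm at most $\rho$, the operator $\lambda/\tau^j$ is a sum of words in the $x_i/\tau^{w_i}\in\cO+\cO u_i$. By the description of $\|\ \|_D$, every $v\in M_C$ with $\|v\|_D<1$ is therefore within $\rho$ of an $\cO$-linear combination of ordered monomials $u^\alpha e_k$.

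Choose a monomial order, and a finite monic Gr\"obner basis of the $\kappa[u]$-module of relations between the images of the $e_k$ in $\overline V_D$. The standard monomials are linearly independent in $\overline V_D$, hence orthonormal in $V_D$. Lift the nonzero coefficients of the Gr\"obner basis to $\cO$. We obtain finitely many vectors of $V_D$, all of norm at most some $\theta$ with $\rho\leq\theta<1$. By the division algorithm, every ordered monomial is within $\theta$ of an $\cO$-linear combination of standard monomials. So the same holds for every vector of norm less than $1$. Rescaling and iterating, we see that the standard monomials span a dense subspace.
\end{proof}

The next lemma reduces the shrinking of one factor of $D$ to a question about a single operator.

\begin{lem}\label{onevariable}
Let $D'\subset D$ be a polydisc obtained by replacing the $j$-th factor of $D$ by $D(c',r')$, and put $y=x_j-c'$. Assume that there are a nonzero seminorm $q$ on $V_D$ and a constant $B$ such that $q(y^lv)\leq Br'^{\,l}\|v\|_D$ for all $l\geq0$ and $v\in V_D$. Then $D'$ meets $M$.
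\end{lem}
\begin{proof}
For $v\in M_C$ let $\|v\|'$ be the infimum of $\max_lr'^{\,l}\|v_l\|_D$ over all finite sums $v=\sum y^lv_l$. We have $q\leq B\|\ \|'$ on $M_C$, and $q$ is continuous on $V_D$. Hence $\|\ \|'\neq0$, and it suffices to check that $\|\ \|'$ satisfies (\ref{constraints}) for $D'$.

The conditions on the $e_k$ and on $y$ are clear. Let $a$ be an element of $\Lambda$ or one of the $x_i-c_i$, $i\neq j$, and let $r_a$ be the bound required of it. Define $a_0=a$ and $a_{\nu+1}=[a_\nu,x_j]$. Since all radii are at least $\rho^N$, (\ref{comm}) shows that $a_\nu$ has norm at most $r'^{\,\nu}r_a$ on $V_D$. The identity $ay^l=\sum_\nu\binom l\nu y^{l-\nu}a_\nu$ now gives $\|av\|'\leq r_a\|v\|'$.
\end{proof}

\begin{lem}\label{shrink}
Assume that $D$ meets $M$ and that $r_j>\rho^N$. Then the $j$-th factor of $D$ can be replaced by a strictly smaller disc $D(c',r')$ so that the resulting polydisc meets $M$. If no nonzero element of $\kappa[u_j]$ annihilates $\overline V_D$, we can moreover take $r'=\rho^N$ and $|c'-c_j|=r_j$.
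\end{lem}
\begin{proof}
Assume first that no nonzero element of $\kappa[u_j]$ annihilates $\overline V_D$. By Lemma \ref{onb} and generic freeness, there is a nonzero $f\in\kappa[u_j]$ such that $\overline V_D[1/f]$ is free and nonzero over $\kappa[u_j,1/f]$. Choose $a\in\cO^\times$ whose reduction is not a root of $f$. Then $u_j-a$ is injective and not surjective on $\overline V_D$. So it is an isometry of $V_D$ onto a proper closed subspace. We apply Lemma \ref{onevariable} with $c'=c_j+\tau_ja$, $r'=\rho^N$ and $q$ the distance to this subspace.

Otherwise $\overline V_D$ is annihilated by $f(u_j)$, where $f=\prod_\nu(T-a_\nu)^e\in\cO[T]$ and the $a_\nu$ have distinct reductions. The finitely many vectors $f(u_j)e_k$ have norm less than $1$, and $f(u_j)$ commutes with each $u^\alpha$ up to an operator of norm at most $\rho$. By Lemma \ref{onb} we get $\|f(u_j)\|\leq\theta$ for some $\theta\in(0,1)$. Thus the $f$-adic completion $\prod_\nu\cO\bbra{T-a_\nu}$ of $\cO[T]$ acts on $V_D$ by operators of norm at most $1$, with $T$ acting as $u_j$. Choose $\nu$ such that the corresponding idempotent $P$ acts nontrivially. As $P(T-a_\nu)^e$ is a multiple of $f$, we have $\|P(u_j-a_\nu)^l\|\leq\theta^{\lfloor l/e\rfloor}$. We apply Lemma \ref{onevariable} with $c'=c_j+\tau_ja_\nu$, $r'=\max(\rho^N,\theta^{1/e}r_j)$ and $q(v)=\|Pv\|_D$.
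\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Step 1: We find a polydisc which meets $M$ and avoids the origin. Let $D_0=\prod_iD(0,\rho^{w_i})$ and $F^jM=F^j\Lambda\cdot M$. Choose elements $v_\nu\in M$ lifting a homogeneous basis of $\gr M$. Then $M_C$ maps to the Banach space with orthogonal basis $(v_\nu)$ and $\|v_\nu\|=\rho^{\deg v_\nu}$. The induced seminorm satisfies (\ref{constraints}). It is the largest one, since (\ref{constraints}) implies $\|v\|\leq\rho^j$ on $F^jM$. Hence $\overline V_{D_0}=\kappa\otimes\gr M$, where $u_i$ acts as the symbol of $x_i$ if we take $\tau_i=\tau^{w_i}$.

Suppose that the symbols of all $x_j$, $j>d'$, are nilpotent on $\gr M$. Then $\sum_{i\leq d'}x_iM$ is open in $M$, and $M$ is finitely generated over $\Fp\bbra{H_n}$ by Nakayama's lemma, which is excluded. So the symbol of some $x_j$ with $j>d'$ is not nilpotent. As $\gr M$ is graded, no nonzero element of $\kappa[u_j]$ annihilates $\overline V_{D_0}$. Lemma \ref{shrink} gives a polydisc $D_1$ which meets $M$ and on which the $j$-th coordinate has absolute value $\rho$.

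Step 2: We shrink $D_1$. By spherical completeness, the intersection of a chain of polydiscs is a polydisc $D$. The infimum of the corresponding seminorms is a seminorm which satisfies (\ref{constraints}) for $D$. If all members of the chain meet $M$, this infimum equals $1$ on some $e_k$, so $D$ meets $M$. By Zorn's lemma there is a minimal polydisc $D\subset D_1$ which meets $M$, and by Lemma \ref{shrink} all its radii equal $\rho^N$. We may take $c_i=0$ for $i\leq d'$. Define a character by $\chi_N(X_i)=1+c_i^{1/p^n}$. It is trivial on $\h$, we have $|\chi_N|=1/2$, and $M\to V_D$ satisfies (\ref{basis}) with $\eps=2^{-N}$.

Step 3: We let $N$ vary. Let $K$ be the metric ultrapower of $C$ for a nonprincipal ultrafilter on the set of integers $N\geq2$. It is a valued field. The elements $(\chi_N(X_i))_N$ define a character $\chi$ with values in $K$, which is trivial on $\h$ and has $|\chi|=1/2$. Let $\eps\leq1/2$. By Lemma \ref{level}, for all large $N$ the character $\chi_N$ has an $\eps$-realization $(V_N,\iota_N)$ of a level $n_0$ independent of $N$. Rescale $\iota_N$ so that the largest norm of the images of a fixed finite set of generators of $M$ over $\Lambda_{n_0}$ is $1$. Then $\|\iota_N(v)\|\leq2^{-j}$ for $v\in\m_{n_0}^jM$. So the $\iota_N$ define a nonzero continuous map from $M$ to the metric ultraproduct of the $V_N$, and this is an $\eps$-realization of $\chi$.
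\end{proof}

\subsection{An inequality of \L ojasiewicz type}\label{loja}

We prove the other half of Theorem \ref{I2}, in a form which also applies to exterior powers.

We give $M$ the $\m_0$-adic filtration. Let $z_1,\dots,z_t\in\Lambda_0$, $t\geq1$, and let $Y\subset M$ be a closed subgroup. We assume:
\begin{enumerate}[label=(\alph*)]
\item each $z_i$ is a homogeneous polynomial over $\Fp$, of a degree $\delta\geq1$ independent of $i$, in elements $g-1$, where $g$ runs through a finite commuting subset of $Q_0$ (which may depend on $i$);
\item $\gr M$ is finitely generated over the ring generated by the images of the $z_i$ in $\gr^\delta\Lambda_0$;
\item $Y$ is stable under $H_0$ and the $z_i$, and is finitely generated over $\Fp\bbra{H_0}$.
\end{enumerate}
We write $Y^j\defeq Y\cap\m_0^jM$.

\begin{prop}\label{linear}
There is an integer $B\geq1$ such that $Y^{Bp^n}\subset I(H_n)Y$ for all large $n$.
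\end{prop}
\begin{proof}
By (b) and noetherianity, $\gr Y$ is generated in degrees at most some $j_0$ over the symbols of the $z_i$. Choose $b$ with $p^b\geq(t+2)\delta$, and put $I=I(H_b)$. By (c), $IY$ is open in $Y$. So we can choose $a$ such that $E\defeq\delta p^a$ satisfies $E>j_0$ and $Y^E\subset IY$.

Put $y_i=z_i^{p^a}$. Over the symbols of the $y_i$, the module $\gr Y$ is generated in degrees less than $(t+1)E$. By completeness,
\begin{equation}\label{gen}
Y^{lE}=\sum_iy_iY^{(l-1)E}\quad\text{for }l\geq t+1.
\end{equation}
By (a), $y_i$ belongs to $\Lambda_a$. Hence $[y_i,I]\subset\m_0^{p^{a+b}}\subset\m_0^{(t+2)E}$. We claim that
\[Y^{(t+l)E}\subset IY^{lE}+Y^{(t+l+1)E}\quad\text{for all }l\geq0.\]
This holds for $l=0$ by the choice of $a$. To pass from $l$ to $l+1$, multiply by $y_i$, sum over $i$, and use (\ref{gen}) and the estimate for $[y_i,I]$.

Since $IY^{lE}$ is closed, iterating the claim gives $Y^{(t+l)E}\subset IY^{lE}$, and therefore $Y^{tlE}\subset I^lY$. Finally $I^{dp^n}\subset I(H_n)\Fp\bbra{H_b}$ for $n\geq b$, because the graded ring of $\Fp[H_b/H_n]$ is commutative and generated by at most $d$ elements of degree one whose $p^n$-th powers vanish. We can take $B=tdE$.
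\end{proof}

Let $z_i(\chi)\in K$ be the element obtained by substituting $\chi(\log g)$ for $g$ in the polynomial of (a).

\begin{cor}\label{vanish}
Let $\chi$ be a character which is trivial on $\h$. Assume that for every $\eps$ it has an $\eps$-realization $(V,\iota)$ with $\iota(Y)\neq0$. Then $z_i(\chi)=0$ for all $i$.
\end{cor}
\begin{proof}
Suppose $c=z_i(\chi)\neq0$. Take $\eps<|c|^B$ and a realization as in the statement, of large level $n$. By (a) and (\ref{real}) we have $\|z_i^{p^n}-c^{p^n}\|\leq\eps^{p^n}<|c|^{p^n}$. So $z_i^{p^n}$ multiplies all norms by $|c|^{p^n}$. Choose $v\in Y$ with $\|\iota(v)\|$ maximal. Proposition \ref{linear} gives $z_i^{Bp^n}v\in I(H_n)Y$. As $\chi$ is trivial on $\h$, the elements of $I(H_n)$ have norm at most $\eps^{p^n}$ on $V$. Hence $|c|^{Bp^n}\|\iota(v)\|\leq\eps^{p^n}\|\iota(v)\|$, a contradiction.
\end{proof}

\subsection{Restrictions and tensor products}

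We deduce Theorem \ref{I2} and Corollary \ref{I3}.

\begin{thm}\label{restriction}
The module $M$ is finitely generated over $\Fp\bbra H$ if and only if, for every valued field $K$, no nontrivial element of $\Delta_K(M)$ is trivial on $\h$.
\end{thm}
\begin{proof}
The condition is sufficient by Proposition \ref{existence}. It is necessary by Corollary \ref{vanish}, applied with $Y=M$ and $z_i=g_i-1$.
\end{proof}

\begin{cor}\label{sln}
Let $\pi_1,\pi_2$ be infinite-dimensional admissible smooth representations of $\SL_n(\Qp)$ over $\Fp$. Then $\pi_1\otimes\pi_2$ is not admissible.
\end{cor}
\begin{proof}
Let $Q=\SL_n(\Zp)$, and let $M_i$ be the dual of $\pi_i$. By Theorem \ref{restriction} for $H=1$, some $\Delta_{K_1}(M_1)$ contains a nontrivial $\chi$. This set is stable under the coadjoint action of $\SL_n(\Qp)$, because it does not depend on $L$. The conjugates of the elementary matrix $E_{1n}$ span $\mathfrak{sl}_n$, so we may assume $u_1\defeq\chi(E_{1n})\neq1$. Let $\gamma=\mathrm{diag}(p^{-1},1,\dots,1,p)$. By Lemma \ref{formal}(i),(ii), the characters $X\mapsto\chi(p^{2j}\Ad(\gamma^j)X)$ lie in $\Delta_{K_1}(M_1)$, and so does their limit $X\mapsto u_1^{X_{1n}}$.

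We find $K_2$ and $u_2\neq1$ for $M_2$ in the same way. View $K_1$ and $K_2$ as extensions of $\Fp(\!(t)\!)$ through $1+t\mapsto u_1$ and $1+t\mapsto u_2^{-1}$. After rescaling one absolute value, both embed over $\Fp(\!(t)\!)$ in a valued field $K$. By Lemma \ref{formal}(ii),(iii), $\Delta_K(M_1\hot M_2)$ then contains a nontrivial character which is trivial on the diagonal. So $M_1\hot M_2$ is not finitely generated over $\Fp\bbra Q$.
\end{proof}

\section{\texorpdfstring{Pro-$p$ groups of type $\FP_m$}{Pro-p groups of type FPm}}\label{groups}

We prove Theorem \ref{I1}. From now on $Q$ is a pro-$p$ group.

\subsection{Exterior powers}\label{exterior}

We show that finite generation of the exterior powers of a module already restricts its support. We keep the module $M$ of \S\ref{support}.

\begin{lem}\label{multiplicity}
Let $\chi\in\Delta_K(M)$ be nontrivial. For all $\eps$ and $m$, there is an $\eps$-realization $(V,\iota)$ of $\chi$ such that $\iota(M)$ spans a $K$-vector space of dimension at least $m$.
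\end{lem}
\begin{proof}
We may assume $\eps<|\chi|$. Take any $\eps$-realization, of level $n$. We may assume that the span $W$ of $\iota(M)$ has finite dimension.

Step 1: We show that an open subgroup acts on $W$ through a sum of characters. Let $g,g'\in Q_n$, and let $P,P'$ be spectral projectors of $g,g'$ on $W$. If $p^j\geq\dim W$, then $g^{p^j}$ is semisimple and its eigenspaces are the generalized eigenspaces of $g$. By Lagrange interpolation, $P$ is a polynomial in $g^{p^j}$ whose coefficients are bounded by $\beta^{p^j}$, for a constant $\beta$ independent of $j$. The same holds for $P'$ and $g'^{\,p^j}$. The commutator of $g^{p^j}$ and $g'^{\,p^j}$ lies in $Q_{2n+2j}$, so
\[\|[P,P']\|\leq\beta^{2p^j}|\chi|^{p^{2j}}.\]
Letting $j\to\infty$ gives $[P,P']=0$. Hence $Q_{n+j}$ acts on $W$ by commuting semisimple operators when $p^j\geq\dim W$.

After increasing $n$, we thus have a continuous homomorphism $\psi:Q_n\to1+\m_K$ and a nonzero continuous $\psi$-equivariant map $f:M\to K$. By (\ref{real}), $|\psi(\exp X)-\chi(X)|\leq\eps^{p^n}$ on $p^nL$. In particular $\psi\neq1$.

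Step 2: We deform $\psi$. The group $Q_n/\ker\psi$ is torsion-free and abelian, so its Iwasawa algebra $R$ is a power series ring over $\Fp$, say in $e$ variables. The kernel $\p$ of $\psi:R\to K$ is a prime of height $l<e$. As $f(M)$ is a finitely generated torsion-free $R/\p$-module, there is a nonzero $\Lambda_n$-linear map $f':M\to R/\p$.

Choose $\phi_1,\dots,\phi_l\in\p$ which generate the maximal ideal of the regular local ring $R_\p$. Choose $\phi_0\in R\setminus\p$ such that $\phi_0\p\subset(\phi_1,\dots,\phi_l)$ and the class of $\phi_0$ lies in $f'(M)$. Consider a small affinoid polydisc over $K$, of dimension $e$ and centred at $\psi$, on which $\phi_0$ does not vanish. By Krull's theorem, $\phi_1,\dots,\phi_l$ have infinitely many common zeros in it. Take $m$ distinct zeros $\psi_1,\dots,\psi_m$. They are continuous homomorphisms $R/\p\to K$, and the maps $\psi_i\circ f'$ are nonzero. These maps are equivariant for distinct characters of $Q_n$, hence linearly independent. If the polydisc is small enough, they define an $\eps$-realization $M\to K^m$ of $\chi$.
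\end{proof}

\begin{prop}\label{wedge}
Let $\chi_1,\dots,\chi_m\in\Delta_K(M)$, $m\geq1$, be nontrivial characters whose product is trivial on $\h$. Then the completed exterior power $\widehat\bigwedge{}^mM$ is not finitely generated over $\Fp\bbra H$.
\end{prop}
\begin{proof}
Suppose that it is. We apply \S\ref{loja} to the module $M^{\hot m}$ over $Q^m$ and to the diagonal subgroup $H$. Let $Y$ be the image of $\sum_{\sigma\in S_m}\mathrm{sgn}(\sigma)\sigma$. In every characteristic, $Y$ is isomorphic to $\widehat\bigwedge{}^mM$. Let $g_i^{(l)}$ be the element $g_i$ of the $l$-th factor of $Q^m$. For $i\leq d$ and $j\leq m$, let $z_{ij}$ be the $(m!/j)$-th power of the $j$-th elementary symmetric function of $g_i^{(1)}-1,\dots,g_i^{(m)}-1$. These elements commute with $S_m$, and the graded ring of $\Fp\bbra{Q_0^m}$ is finite over their symbols. So (a), (b) and (c) hold.

Given $\eps$, choose $\eps$-realizations $(V_l,\iota_l)$ of the $\chi_l$ as in Lemma \ref{multiplicity}. We can choose linear forms on the $V_l$, one after the other, whose composites $f_l:M\to K$ with the $\iota_l$ are linearly independent over $K$. There are then $v_1,\dots,v_m\in M$ with $\det(f_l(v_j))\neq0$. It follows that the $\eps$-realization $\iota_1\otimes\cdots\otimes\iota_m$ of $(\chi_1,\dots,\chi_m)$ is nonzero on $Y$. By Corollary \ref{vanish}, for each $i$ all elementary symmetric functions of the $\chi_l(X_i)-1$ vanish. So all $\chi_l$ are trivial, a contradiction.
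\end{proof}

\subsection{The main theorem}

We combine the above with standard facts on the homology of abelian groups. We consider an extension (\ref{ext}) and put $M\defeq A/pA$. Homology has coefficients in $\Fp$.

The first lemma is due to King (\cite{Kin99a}). We recall the argument.

\begin{lem}\label{king}
The group $\Gamma_H$ is of type $\FP_m$ if and only if $H_i(A)$ is finitely generated over $\Fp\bbra H$ for all $i\leq m$.
\end{lem}
\begin{proof}
Assume that $H_j(A)$ is finitely generated for $j<i$. Then all groups $H_l(H,H_j(A))$ with $j<i$ are finite, as $\Fp\bbra H$ is noetherian. By the Hochschild--Serre spectral sequence, $H_i(\Gamma_H)$ is finite if and only if $H_0(H,H_i(A))$ is. We conclude by Nakayama's lemma and induction on $i$.
\end{proof}

\begin{lem}\label{homology}
The $Q$-module $H_i(A)$ contains $\widehat\bigwedge{}^iM$. It has a finite filtration whose factors are subquotients of the modules $M^{\hot j}$, $j\leq i$.
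\end{lem}
\begin{proof}
For any abelian group $B$, the Pontryagin product gives an injection $\bigwedge^i(B/pB)\to H_i(B)$ (\cite[Thm.V.6.4]{Bro82}). The first assertion follows by passing to the limit over the finite quotients of $A$.

As $A$ is noetherian, $p^eA$ is torsion-free for some $e$. The homology of $p^eA$ is the completed exterior algebra on $p^eA/p^{e+1}A$. The cohomology of an elementary abelian pro-$p$ group $B$ is, naturally in $B$, the symmetric algebra on the dual of $B$ if $p=2$. For odd $p$ it is the tensor product of an exterior and a symmetric algebra on this dual. So $H_l(B)$ is a sum of subquotients of the $B^{\hot j}$, $j\leq l$. Each $p^lA/p^{l+1}A$ is a quotient of $M$. The second assertion now follows from the Hochschild--Serre spectral sequences for $A\supset pA\supset\cdots\supset p^eA$.
\end{proof}

\begin{thm}\label{main}
The following are equivalent for $m\geq1$:
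\begin{enumerate}
\item $\Gamma_H$ is of type $\FP_m$;
\item $A^{\hot m}$ is finitely generated over $\Zp\bbra H$;
\item for every valued field $K$, if $\chi_1,\dots,\chi_m\in\Delta_K(M)$ and $\chi_1\cdots\chi_m$ is trivial on $\h$, then every $\chi_i$ is trivial.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume $M\neq0$. By Nakayama's lemma, (ii) means that $M^{\hot m}$ is finitely generated over $\Fp\bbra H$. This is equivalent to (iii), by Lemma \ref{formal}(iii) and Theorem \ref{restriction} for the diagonal subgroup $H$ of $Q^m$.

Assume (ii). Since $Q$ is pro-$p$, the trivial module is a quotient of $M$. So $M^{\hot j}$ is finitely generated for all $j\leq m$, and (i) follows from Lemmas \ref{king} and \ref{homology}.

Assume (i). By the same lemmas, $\widehat\bigwedge{}^jM$ is finitely generated over $\Fp\bbra H$ for $j\leq m$. If (iii) failed, we could discard the trivial $\chi_i$ and contradict Proposition \ref{wedge}.
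\end{proof}

\begin{rem}
Condition (ii) holds for $A$ if and only if it holds for $A\oplus A$. So if $\Gamma$ is of type $\FP_m$, then so are all fibre products $\Gamma\times_Q\cdots\times_Q\Gamma$.
\end{rem}

\section{Two finitely presented groups}

We prove Theorem \ref{I4}. By Theorem \ref{main} and Nakayama's lemma, a finitely generated $\Fp\bbra Q$-module $A$ gives a finitely presented group $A\rtimes Q$ as soon as the $Q$-coinvariants of $A\hot A$ are finite.

\subsection{A metacyclic quotient}

We twist the natural action of $\Zp\rtimes\Zp$ on $\Fp\bbra\Zp$ by a unit.

Let $Q=\Zp\rtimes\Zp$ have generators $b,\gamma$ with $\gamma b\gamma^{-1}=b^{1+p^3}$. Let $\gamma_0$ be the ring automorphism of $A\defeq\Fp\bbra x$ given by $1+x\mapsto(1+x)^{1+p^3}$. Put $u(x)=1+x^2$ if $p$ is odd and $u(x)=1+x^3$ if $p=2$. The formulas
\[b\cdot f\defeq(1+x)f,\qquad\gamma\cdot f\defeq u\,\gamma_0(f)\]
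define a continuous action of $Q$ on $A$, for which $A$ is a cyclic module.

\begin{thm}\label{metacyclic}
The group $\Gamma=A\rtimes Q$ is finitely presented, and no open subgroup of $\Gamma$ is nilpotent-by-nilpotent.
\end{thm}
\begin{proof}
The $b$-coinvariants of $A\hot A=\Fp\bbra{x,x'}$ form the ring $\Fp\bbra x$, in which $1+x'=(1+x)^{-1}$. On this ring $\gamma$ acts as $u(x)u(x')\gamma_0$. The series $u(x)u(x')-1$ begins with $2x^2$ if $p$ is odd and with $x^4$ if $p=2$. The operator $\gamma_0-1$ raises the $x$-adic valuation by at least $p^3-1>4$. Hence $\gamma-1$ raises the valuation by exactly $2$ or $4$, and its cokernel is finite. So $\Gamma$ is finitely presented.

An open subgroup $\Gamma'$ contains $x^nA$, $b^{p^n}$ and $\gamma^{p^n}$ for some $n$. Let $N$ be a normal subgroup of $\Gamma'$ with nilpotent quotient. Taking iterated commutators, we see that $N$ contains a nonzero element of $A$ and an element $b^c$ with $c\neq0$. Since $b^c-1$ is injective on $A$, the group $N$ is not nilpotent.
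\end{proof}

\subsection{The Iwasawa algebra of the quaternion group}

We describe generators and relations for the Iwasawa algebra of the second group. Until the end we assume $p\geq7$.

Write $D=\mathbb Q_{p^2}\oplus\mathbb Q_{p^2}\varpi$, where $\varpi^2=p$ and conjugation by $\varpi$ is the Frobenius of $\mathbb Q_{p^2}$. Let $U_i$ be the group of elements of reduced norm one in $1+\varpi^i\cO_D$, and put $Q\defeq U_1\cong(1+\varpi\cO_D)/(1+p\Zp)$. Commutators of elements of $U_i$ and $U_j$ lie in $U_{i+j}$, and $U_{i+2}$ consists of the $p$-th powers of the elements of $U_i$. The commutator subgroup of $Q$ is $U_2$, we have $Q/U_2\cong\Fq$, and $U_2/U_3$ has order $p$.

Let $\Lambda\defeq\Fq\bbra Q$, with maximal ideal $\m$. The graded ring $\gr\Lambda$ is the enveloping algebra of the Heisenberg Lie algebra on two generators of degree one (\cite[\S2]{HW24a}). The Teichm\"uller subgroup $T\cong\Fq^\times$ of $D^\times$ acts on $\Lambda$ by conjugation. We say that an element has {\it weight} $w\in\mathbb Z/(p+1)$ if $t\in T$ acts on it by $t^{(p-1)w}$. The weights of $\m/\m^2$ are $1$ and $-1$.

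\begin{lem}\label{relations}
There are generators $y,z$ of $\m$, of weights $1$ and $-1$, with the following properties, where $h\defeq[y,z]$.
\begin{enumerate}
\item We have $[y,h]=F_1(y,z)$ and $[z,h]=F_2(y,z)$, where $F_1,F_2$ are noncommutative power series over $\Fp$ that involve only words of length at least $p$.
\item The word $y^p$ does not occur in $F_1$, and its coefficient $a$ in $F_2$ is nonzero.
\item There are $g_0\in U_2$ and $\beta\in\Fq^\times$ such that $g_0\equiv\exp(\beta h)\pmod{\m^p}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\tau$ be the involution of $\Lambda$ which acts as conjugation by $\varpi$ on $Q$ and as the Frobenius on $\Fq$. It preserves each weight space.

In $\Lambda/\m^p$ the logarithm and the exponential are defined and the Campbell--Hausdorff formula holds. The group $U_3$ has trivial image in this ring, so $U_2$ has central image. Let $g',g''$ generate $Q$, and put $g_0=g'g''g'^{-1}g''^{-1}$. Then $\Ad(g')\log g''=\log g''+\log g_0$, whence $[\log g',\log g'']=\log g_0$. So the span of $\log g'$, $\log g''$ and $\log g_0$ is a Lie algebra which contains $\log g$ for all $g\in Q$. It is therefore stable under $T$ and $\tau$. It contains $\tau$-fixed vectors $y,z$ of weights $1,-1$ that form a basis of $\m/\m^2$, and $[y,z]$ is a nonzero multiple of the central element $\log g_0$. Lift $y,z$ to $\tau$-fixed elements of $\Lambda$ of the same weights. Then (iii) holds, and $[y,h],[z,h]\in\m^p$. Averaging over $T$ and $\tau$, we obtain (i), with all words of $F_1$ of weight $1$ and all words of $F_2$ of weight $-1$. In particular $y^p$ does not occur in $F_1$.

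The leading terms of the two relations in (i) are defining relations for $\gr\Lambda$. So these two relations define $\Lambda$ as a quotient of the ring of noncommutative power series in $y,z$. The quotient of $\Lambda$ by the two-sided ideal generated by $z$ is thus $\Fq\bbra y/(F_1(y,0),F_2(y,0))$. Being commutative, it is a quotient of $\Fq[Q/U_2]$, in which $y^p=0$. This forces $a\neq0$.
\end{proof}

\subsection{A quotient with simple Lie algebra}

We construct the module of Theorem \ref{I4}(ii).

Over a finite extension $k$ of $\Fq$, the quotient of $\gr k\bbra Q$ by the ideal $(yz,zy)$ is $k[y,z]/(yz)$. The {\it multiplicity} of a finitely generated module over this ring is the sum of its generic ranks along the two axes. We need the following result of Hu and Wang. One can take for $\pi$ their representation $\mathrm{JL}(\overline\rho)$, where $\overline\rho$ is a generic irreducible two-dimensional mod $p$ representation of the absolute Galois group of $\Qp$.

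\begin{thm}[{\cite[Thm.4.19]{HW24b}, see also the introduction of \cite{Xia26}}]\label{HW}
For a suitable finite extension $k$ of $\Fq$, there is an admissible smooth representation $\pi$ of $D^\times$ over $k$, with a central character, whose dual $M$ has the following property. The graded module $\gr M$ for the $\m$-adic filtration is annihilated by $(yz,zy)$ and has multiplicity $4$.
\end{thm}

Conjugation by $\varpi$ exchanges the two axes, so $(\gr M)[y^{-1}]$ is free of rank $2$ over $k[y^{\pm1}]$. The powers of $y$ form an Ore set in $\gr k\bbra Q$, since $y^p$ is central there. As in \cite[\S3.1]{BHH}, we let $V$ be the microlocalization of $M$ at this set (\cite[Ch.IV]{LvO}). It is a complete filtered $k\bbra Q$-module with a compatible action of $T$, and $\gr V=(\gr M)[y^{-1}]$. So $V$ has dimension $2$ over $F\defeq k(\!(y)\!)$. It has a basis $e_1,e_2$ of eigenvectors for $T$ such that the $j$-th step of its filtration is $y^j(k\bbra ye_1+k\bbra ye_2)$.

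For a $k$-linear operator $P$ on $V$ we write $P=O(j)$ if $P$ raises the filtration by at least $j$. The symbols of $z$ and $h$ act by zero on $\gr V$. With Lemma \ref{relations}, this gives
\begin{equation}\label{orders}
z=O(2),\quad h=O(3),\quad[y,h]=O(p+1),\quad[z,h]=ay^p+O(p+1).
\end{equation}
Put $s\defeq(p+1)/2$. Since $a\in\Fp^\times$, there is $c\in\Fq^\times$ with $c^2=-2a$.

\begin{lem}\label{slope}
After multiplying $e_2$ by a suitable power of $y$, and changing the filtration accordingly, we have $z=O(s-1)$ and $h=O(s)$. Moreover $y^{-s}h$ acts $k[y^{\pm1}]$-linearly on $\gr V$, with eigenvalues $c$ and $-c$.
\end{lem}
\begin{proof}
For an operator $P=O(j)$, let $P_0=O(j)$ be the $F$-linear operator that agrees with $P$ on $e_1,e_2$. If $[y,P]=O(l)$, then $[y^n,P]=O(l+n-1)$ for all $n\in\mathbb Z$, so $P-P_0=O(l-1)$. In particular $h=h_0+O(p)$.

Let $\partial=O(-1)$ be the operator that differentiates the coordinates in the basis $e_1,e_2$ with respect to $y$. Put $w=z+h_0\partial=O(2)$. Then $[y,w]=h-h_0=O(p)$, so $w=w_0+O(p-1)$. Substituting $z=w-h_0\partial$ in (\ref{orders}), we obtain an identity between $2\times2$ matrices over $F$:
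\[[w_0,h_0]-h_0\frac{dh_0}{dy}=ay^p+O(p+1).\]
Taking traces gives
\begin{equation}\label{trace}
\frac d{dy}\tr(h_0^2)\equiv-4ay^p\pmod{y^{p+1}}.
\end{equation}
Write $h_0=(h_{ij})$. Since $h$ has weight $0$, the series $h_{11}$, $h_{22}$ and $h_{12}h_{21}$ are fixed by $T$. They have positive valuation, so they lie in $y^{p+1}k\bbra{y^{p+1}}$. By (\ref{trace}), the leading term of $h_{12}h_{21}$ is $c^2y^{2s}$. Hence $h_{21}$ and $h_{12}$ have valuations $s+\delta$ and $s-\delta$ for some integer $\delta$, and $|\delta|\leq s-3$ because $h=O(3)$.

Replace $e_2$ by $y^\delta e_2$. An operator which was $O(j)$ is now $O(j-|\delta|)$, so $h-h_0=O(s+2)$. The matrix $y^{-s}h_0$ is now integral. Its reduction has zero diagonal and has square $c^2$. This proves the assertions about $h$.

The vectors $e_1$ and $y^se_2$ now have the same eigencharacter under $T$. Since $z$ has weight $-1$, the vector $z(y^ne_i)$ is a sum of multiples of vectors $y^{n+l}e_j$, where $l\equiv-1\pmod{2s}$ if $j=i$ and $l\equiv s-1\pmod{2s}$ if $j\neq i$. By (\ref{orders}) we have $l\geq2$ in the first case and $l\geq2-|\delta|>-s-1$ in the second. In both cases $l\geq s-1$.
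\end{proof}

We use the new filtration from now on. For $g\in Q$, let $\lambda(g)\in\Fq$ be the coefficient of $y$ in $g-1$ modulo $\m^2$. The map $\lambda:Q/U_2\to\Fq$ is a nonzero $T$-equivariant homomorphism, hence a bijection. Lemmas \ref{relations}(iii) and \ref{slope} give
\begin{equation}\label{symbols}
g-1=\lambda(g)y+O(2),\qquad g_0-1=\beta h+O(s+1).
\end{equation}
The group $U_2$ is generated by $g_0$ and $U_3$. Taking $p^n$-th powers, we deduce
\begin{equation}\label{deep}
g-1=O(p^n)\ \text{ for }g\in U_{2n+1},\qquad g-1=O(sp^n)\ \text{ for }g\in U_{2n+2}.
\end{equation}

\begin{prop}\label{line}
The lattice $V^0=k\bbra ye_1+k\bbra ye_2$ has a direct summand $A$, as a filtered $k\bbra Q$-module, such that $\gr A\cong k[y]$ is the $c$-eigenspace of $y^{-s}h$ in $\gr V^0$.
\end{prop}
\begin{proof}
Choose $g_1\in Q$ with $\lambda(g_1)=1$. The operator $g_1-1$ is invertible on $V$ by (\ref{symbols}). For even $n$ put
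\[u_n\defeq(\beta c)^{-1}\big(g_1^{p^n}-1\big)^{-s}\big(g_0^{p^n}-1\big).\]
Then $u_n=O(0)$. Since $\beta c\in\Fq$, the operator $u_n$ acts on $\gr V$ as the involution $c^{-1}y^{-s}h$.

Let $g\in Q$. Its commutators with $g_1^{p^n}$ and $g_0^{p^n}$ lie in $U_{2n+2}$ and $U_{2n+3}$ respectively. By (\ref{deep}), conjugation by $g$ changes $g_1^{p^n}-1$ by $O(sp^n)$ and changes $g_0^{p^n}-1$ by $O(p^{n+1})$. As $p-s=s-1$, we get
\[gu_ng^{-1}-u_n=O\big((s-1)p^n\big).\]
The filtered $k$-linear endomorphisms of $V^0$ form a profinite ring, because $k$ is finite. So a subsequence of $(u_n)$ converges to an endomorphism $u$. It commutes with $Q$ and acts on $\gr V^0$ as $c^{-1}y^{-s}h$. Since $u^2=1+O(1)$ and $p$ is odd, the binomial series defines an involution $u(u^2)^{-1/2}$ with the same two properties. We let $A$ be its fixed space.
\end{proof}

\begin{thm}\label{quaternion}
The module $A$ is infinite and $Q$ acts faithfully on it. If $p\equiv3\pmod4$, then $A\rtimes Q$ is finitely presented.
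\end{thm}
\begin{proof}
By (\ref{symbols}), $A$ is free of rank one over $k\bbra{g_1-1}$. So it is infinite and finitely generated over $\Fp\bbra Q$, and the kernel of the action of $Q$ is not open. This kernel is then trivial, as $Q$ is torsion-free with simple Lie algebra.

Give $A\hot_{\Fp}A$ the tensor product filtration. Its graded module is
\[(k\otimes_{\Fp}k)[y_1,y_2]=\prod_{\sigma\in\mathrm{Gal}(k/\Fp)}k[y_1,y_2].\]
For the diagonal action, $g-1$ raises the filtration by $1$ and $g_0-1$ raises it by $s$. On the factor indexed by $\sigma$, the induced maps are the multiplications by
\[\lambda(g)y_1+\sigma(\lambda(g))y_2\qquad\text{and}\qquad\beta c\,y_1^s+\sigma(\beta c)\,y_2^s.\]
If $\sigma$ is nontrivial on $\Fq$, the linear forms obtained for $g\in Q$ generate the ideal $(y_1,y_2)$. If $\sigma$ is trivial on $\Fq$, we obtain the ideal $(y_1+y_2,\,y_1^s+y_2^s)$. When $p\equiv3\pmod4$ the integer $s$ is even, and this ideal equals $(y_1+y_2,\,y_1^s)$. In both cases the ideal has finite codimension. By completeness, the $Q$-coinvariants of $A\hot_{\Fp}A$ are finite.
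\end{proof}

\begin{rem}
The module $A$ is not stable under $T$, which does not preserve the eigenspaces of $y^{-s}h$. This should be compared with the theorem of Xiao that excludes multiplicity $2$ for locally analytic representations of the full group $D^\times$ (\cite{Xia26}). We do not know whether a module as in Theorem \ref{I4}(ii) exists when $p\equiv1\pmod4$.
\end{rem}

\end{document}
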